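\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,booktabs}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Cl}{\mathrm{Cl}}
\title{The Approximation Threshold of Vector Bin Packing}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
For fixed $d$, the best asymptotic approximation ratio known for $d$-dimensional Vector Bin Packing is $\ln d+O(1)$, and the best hardness factor is $c\ln d$ for an unspecified constant $c>0$. We show that the threshold is $(1-o(1))\ln d$ and that its lower order term is unbounded.
\begin{enumerate}
\item Vector Bin Packing is NP-hard to approximate within $\ln d-O(\ln\ln d)$.
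\item It has a randomized algorithm with ratio $\ln d-\Omega(\ln\ln\ln d)$. This comes from an improvement of the Lov\'asz--Stein bound for unweighted set cover by an unbounded additive term.
\item If the entries have a common denominator that is polynomial in the optimum, the threshold drops to $(\frac12+o(1))\ln d$.
\end{enumerate}
We also prove the optimal $\Omega(\log d/\log\log d)$ hardness of Vector Scheduling, assuming $\mathsf{NP}\nsubseteq\mathsf{DTIME}(n^{O(\log\log n)})$.
\end{abstract}

\section{Introduction}

Jobs that consume several resources are naturally modelled as vectors in $[0,1]^d$. Vector Bin Packing asks for the fewest bins that hold the vectors, where a bin has capacity $1$ in each coordinate. Vector Scheduling fixes the number of machines and asks for the smallest maximum load.

For Vector Bin Packing with fixed $d$, Chekuri and Khanna~\cite{CK04} achieved asymptotic ratio $O(\log d)$. The Round \& Approx framework of Bansal, Caprara and Sviridenko~\cite{BCS09} brought this to $1+\ln d+\epsilon$. Kulik, Mnich and Shachnai~\cite{KMS23} subtracted a further positive term, which tends to $0$ as $d$ grows. On the other side, Sandeep~\cite{San21} proved NP-hardness within $c\ln d$ for some $c>0$. He embeds set systems with sets of size $k$ in $k^{O(1)}$ dimensions, and the constant is lost both in this embedding and in the underlying set cover hardness.

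For Vector Scheduling with $d$ in the input, the best ratio is $O(\log d/\log\log d)$~\cite{HS19,IKKP19}. Sandeep~\cite{San21} proved hardness within $(\log d)^{1-\epsilon}$ assuming $\mathsf{NP}\nsubseteq\mathsf{ZPTIME}(n^{\mathrm{polylog}\,n})$, and within $(\log d)^{\Omega(1)}$ assuming $\mathsf{NP}\nsubseteq\mathsf{DTIME}(n^{O(\log\log n)})$.

\subsection{Our Results}

\subsubsection{Hardness of Vector Bin Packing}

Our main result determines the leading constant.

\begin{theorem}\label{thm:hard}
There are constants $C,d_0$ such that for every fixed $d\ge d_0$, no polynomial time algorithm for $d$-dimensional Vector Bin Packing has asymptotic ratio $\ln d-C\ln\ln d$, unless $\mathsf P=\mathsf{NP}$.
\end{theorem}

Like~\cite{San21}, we realize a set cover instance by vectors. We do not ask the feasible bins to be exactly the subsets of the given sets. We only ask that any two items in a bin lie in a common set. When every element lies in $\mathrm{polylog}\,k$ sets, this can be enforced in $k\,\mathrm{polylog}\,k$ dimensions. The key is to use geometrically separated scales, so that one large item can test all the other items of its bin using just two coordinates. We then build set cover instances with gap $\ln k-O(\ln\ln k)$ in which any two sets share few elements. In these instances, every additional bin allowed by the weaker requirement is too small to matter.

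\subsubsection{Algorithms for Vector Bin Packing}

It is natural to guess that Theorem~\ref{thm:hard} can be strengthened to $\ln d-O(1)$, matching Round \& Approx. The guess is false.

\begin{theorem}\label{thm:alg}
For every large fixed $d$, a randomized polynomial time algorithm packs any instance into an expected number of bins that is at most
\[
\left(\ln d-\tfrac19\ln\ln\ln d+O(1)\right)\OPT+O_d(1).
\]
The same expression, with the value of the configuration LP in place of $\OPT$, is an upper bound on $\OPT$.
\end{theorem}

By the second statement, even the gap problem with factor $\ln d-O(1)$ is in $\mathsf P$ for large $d$. The theorem rests on a result about arbitrary set systems.

\begin{theorem}\label{thm:cover}
Given a fractional cover of value $\tau$ by sets of size at most $k$, with $k$ large, a randomized polynomial time algorithm finds a cover of expected size at most $(\ln k-\frac19\ln\ln\ln k+O(1))\tau$.
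\end{theorem}

The algorithm interleaves randomized rounding with greedy steps. The greedy steps cost only $\tau$ in total, and we show that they allow the rounding to stop early.

The vectors in Theorem~\ref{thm:hard} have entries with $\Theta_d(n)$ bits, whereas the embedding of~\cite{San21} can be carried out with denominators $O_d(n)$. High precision turns out to be necessary for the constant $1$.

\begin{theorem}\label{thm:prec}
Let $d$ be large and fixed, and suppose that all entries are multiples of $1/Q$, where $Q\ge2$.
\begin{enumerate}
\item[(a)] Asymptotic ratio $\frac12\ln d-C\ln\ln d$ is NP-hard for an absolute constant $C$, even if $Q=O_d(\OPT)$.
\item[(b)] A randomized polynomial time algorithm uses at most $(\frac12\ln d+O(1))\OPT+O_d(\log^dQ)$ bins in expectation.
\end{enumerate}
\end{theorem}

\subsubsection{Vector Scheduling}

The Label Cover instances that we use also give a short proof of the following bound. It matches~\cite{HS19,IKKP19} and strengthens both results of~\cite{San21} quoted above.

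\begin{theorem}\label{thm:vs}
There is $c>0$ such that, unless $\mathsf{NP}\subseteq\mathsf{DTIME}(n^{O(\log\log n)})$, Vector Scheduling with $d$ in the input has no polynomial time $(c\log d/\log\log d)$-approximation.
\end{theorem}

Table~\ref{tab} collects these bounds.

\begin{table}[ht]
\centering\small
\begin{tabular}{@{}lll@{}}\toprule
Problem & Algorithm & Hardness\\\midrule
VBP, previous & $\ln d+O(1)$ \cite{BCS09,KMS23} & $\Omega(\log d)$ \cite{San21}\\
VBP & $\ln d-\Omega(\ln\ln\ln d)$ & $\ln d-O(\ln\ln d)$\\
VBP, $Q\le\mathrm{poly}(\OPT)$ & $\frac12\ln d+O(1)$ & $\frac12\ln d-O(\ln\ln d)$\\
VS & $O(\log d/\log\log d)$ \cite{HS19,IKKP19} & $\Omega(\log d/\log\log d)$\\\bottomrule
\end{tabular}
\caption{Bounds for Vector Bin Packing (VBP, asymptotic, fixed $d$) and Vector Scheduling (VS). Uncited entries are proved here.}\label{tab}
\end{table}

\subsection{Related Work}

\noindent\textbf{Set cover.} For sets of size at most $k$, the classical bound on the integrality gap and on the greedy algorithm is $H_k=\ln k+O(1)$~\cite{Joh74,Ste74,Lov75}. In the unweighted case, the best earlier ratio that we know of is about $H_k-0.6402$~\cite{FY11}; see~\cite{GLL23} for the history. Trevisan~\cite{Tre01} proved hardness within $\ln k-O(\ln\ln k)$, building on Feige~\cite{Fei98}. Kumar, Arya and Ramesh~\cite{KAR00} proved logarithmic hardness when sets meet in at most one element. Our instances combine the partition systems of~\cite{Fei98,Tre01,Mos15} with random copies of the sets. Cohen-Addad, Karthik and Lee~\cite{CKL21} used such copies to obtain high girth instances of maximum coverage.

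\smallskip\noindent\textbf{Threshold dimension.} Describing a graph by linear inequalities goes back to Chv\'atal and Hammer~\cite{CH77}. Francis, Majumder and Mathew~\cite{FMM22} showed that a graph of maximum degree $\Delta$ is an intersection of $\Delta\,\mathrm{polylog}\,\Delta$ threshold graphs. Our embedding is a constructive version of this for graphs that come from set systems, and its two colorings follow the method of F\"uredi and Kahn~\cite{FK86} for poset dimension.

\subsection{Organization}

Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:hard} proves the lower bounds for Vector Bin Packing, using a set cover result proved in Appendix~\ref{app}. Section~\ref{sec:alg} gives the algorithms, Section~\ref{sec:vs} treats Vector Scheduling, and Section~\ref{sec:conc} lists open problems.

\section{Preliminaries}\label{sec:prelim}

\noindent\textbf{Problem Statements.} The input consists of rational vectors in $[0,1]^d$, written in binary. A set of vectors \emph{fits}, or is a \emph{configuration}, if its sum is at most $1$ in each coordinate. In Vector Bin Packing, $\OPT$ is the least number of configurations that partition the input. The asymptotic ratio of an algorithm is the limit superior of its worst ratio as $\OPT\to\infty$. In Vector Scheduling we partition the input among $m$ machines. The \emph{makespan} is the largest coordinate of the sum on any machine.

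\smallskip\noindent\textbf{Fractional Covers.} A fractional cover of $V$ gives weights $x_S\ge0$ to a family of sets, with $\sum_{S\ni v}x_S\ge1$ for all $v$. Its value is $\tau=\sum_Sx_S$. Moving weight from sets $S$ to $S\setminus\{v\}$ adds at most one set per element and turns all these inequalities into equalities. We always assume this has been done. The \emph{configuration LP} asks for a fractional cover by configurations of least value. For fixed $d$ and $\epsilon>0$, it can be solved within a factor $1+\epsilon$ in polynomial time~\cite{BCS09}.

\smallskip\noindent\textbf{Label Cover.} An instance is a bipartite graph on $L\cup R$ with a map $\pi_{vu}:\Sigma_L\to\Sigma_R$ for each edge $vu$, where $v\in L$ and $u\in R$. A labeling $\sigma$ satisfies the edge if $\pi_{vu}(\sigma(v))=\sigma(u)$. We use the parallel repetition~\cite{Raz98} of the $3$-coloring game on $5$-regular graphs~\cite[Proposition~15]{FHKS02}. The following form appears in~\cite[Section~2]{CKN18}.

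\begin{theorem}\label{thm:lc}
There is $c_0\in(0,1]$ such that for every $\ell\ge1$, a $3$-SAT instance of size $n$ can be reduced in time $n^{O(\ell)}$ to Label Cover on a simple graph with left degree $2^\ell$, right degree $5^\ell$, $|\Sigma_L|=6^\ell$ and $|\Sigma_R|=3^\ell$, with the following guarantees.
\begin{enumerate}
\item (Completeness.) For a satisfiable instance, there are $6^\ell$ labelings that each satisfy all edges and that together give every left vertex every label exactly once.
\item (Soundness.) Otherwise, no labeling satisfies more than a $2^{-c_0\ell}$ fraction of the edges.
\end{enumerate}
\end{theorem}

\section{Hardness of Vector Bin Packing}\label{sec:hard}

Following~\cite{San21}, the \emph{packing dimension} of a family of subsets of $V$ is the least $d$ for which some map $V\to[0,1]^d$ makes exactly the members of the family fit. A set system $\cS$ is \emph{$(k,F)$-bounded} if its sets have size at most $k$ and each element lies in at most $F$ sets. Call two distinct elements adjacent if some set contains both, and let $\Cl(\cS)$ be the family of cliques of this graph.

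\subsection{Packing Dimension of the Family of Cliques}

\begin{theorem}\label{thm:embed}
If $\cS$ is $(k,F)$-bounded and $k\ge2$, then $\Cl(\cS)$ has packing dimension $O(kF^3\log(kF))$. There is also an embedding in $O(k^2F^4\log(kF))$ dimensions whose entries are multiples of $1/(2|V|+1)$. For fixed $k,F$, both can be computed in polynomial time.
\end{theorem}

Put $K=kF$. All degrees are less than $K$, so cliques have at most $K$ vertices. We start with the two-dimensional building block.

\begin{lemma}\label{lem:block}
For every independent set $U$ there is $f:V\to[0,1]^2$ such that:
\begin{enumerate}
\item[(A)] every clique fits;
\item[(B)] if $u\in U$, and $w\ne u$ is not adjacent to $u$ and has at most one neighbor in $U$, then $\{u,w\}$ does not fit.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $U=\{u_1,\dots,u_m\}$ and $i'=m+1-i$. Set $f(u_i)=(1-K^{-2i},\,1-K^{-2i'})$. For $w\notin U$, set
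\[
f(w)=\begin{cases}
(K^{-1},K^{-1})&\text{if $w$ has no neighbor in $U$},\\
(K^{-2i-1},K^{-2i'-1})&\text{if $u_i$ is its only neighbor in $U$},\\
(0,0)&\text{otherwise.}
\end{cases}
\]
A clique avoiding $U$ has at most $K$ vectors, with entries at most $1/K$. In a clique containing $u_i$, every other vector is at most $(K^{-2i-1},K^{-2i'-1})$. Both kinds of clique fit.

For (B), let $u=u_i$. If $w\in U$, or $w$ has no neighbor in $U$, then the first entry of $f(w)$ is at least $K^{-1}>K^{-2i}$. Otherwise the only neighbor of $w$ in $U$ is some $u_j$ with $j\ne i$. If $j<i$, then $K^{-2j-1}>K^{-2i}$ and the first coordinate overflows. If $j>i$, then $j'<i'$ and the second coordinate overflows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:embed}]
Greedily partition $V$ into independent sets $V_1,\dots,V_K$. The neighborhood of a vertex is covered by $F$ cliques, so every vertex has at most $F$ neighbors in each $V_i$. Also greedily compute a coloring $\chi:V\to[K^2]$ in which vertices at distance one or two have different colors.

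Let $\mathcal I$ be a family of subsets of $[K^2]$ with the following property: for every color $a$ and every set $B$ of at most $F$ other colors, some member contains $a$ and avoids $B$. A random subset of density $1/(F+1)$ does this for a given $(a,B)$ with probability at least $1/(e(F+1))$, and there are at most $K^{2F+2}$ pairs $(a,B)$. So we can take $|\mathcal I|=O(F^2\log K)$, and find $\mathcal I$ by exhaustive search.

Concatenate the maps of Lemma~\ref{lem:block} for the sets $U=V_i\cap\chi^{-1}(I)$, over all $i\in[K]$ and $I\in\mathcal I$. This uses $2K|\mathcal I|$ coordinates, and all cliques fit. Now let $u\in V_i$ and $w$ be distinct and non-adjacent. Choose $I$ that contains $\chi(u)$ and avoids every other color found on the neighbors of $w$ in $V_i$. These neighbors have distinct colors, so at most one of them is in $U$. By (B), the pair $\{u,w\}$ does not fit. Hence exactly the cliques fit.

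For the second embedding, let $Q=2|V|+1$. For each $U$ above and each class $V_j$, use two coordinates as follows. Map $u_i$ to $(1-i/Q,\,1-i'/Q)$. Map $w\in V_j\setminus U$ to $(1,1)$, $(i/Q,i'/Q)$ or $(0,0)$, according to the three cases in Lemma~\ref{lem:block}. Map everything else to $(0,0)$. A clique has at most one vertex in $U$ and at most one in $V_j$, which gives (A). Property (B) holds for $w\in U\cup V_j$ by the same case analysis. Taking all $j$ multiplies the dimension by $K$.
\end{proof}

\subsection{From Set Cover to Vector Bin Packing}

We need set cover instances with small intersections and a robust soundness guarantee. The proof of the next theorem is in Appendix~\ref{app}.

\begin{theorem}\label{thm:sc}
For every large fixed integer $t$, there are $P=t^{O(1)}$ and $k=t^{O(1)}e^t$ for which the following problem is NP-hard. Given an integer $m$ and a $(k,P)$-bounded system in which any two sets share at most $P$ elements, distinguish between these cases:
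\begin{enumerate}
\item (Completeness.) Some $m$ sets cover $V$.
\item (Soundness.) Any $tm$ sets leave more than $P^3tm$ elements uncovered.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:clique}
In such a system, every clique $B$ with $|B|>P^3$ is contained in a set.
\end{lemma}

\begin{proof}
The sets through any one element of $B$ cover $B$, so some set $S$ has $|S\cap B|>P^2$. Suppose $w\in B\setminus S$. The at most $P$ sets through $w$ cover $S\cap B$, and each meets $S$ in at most $P$ elements. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:hard} and~\ref{thm:prec}(a)]
Apply the first embedding of Theorem~\ref{thm:embed} to the system of Theorem~\ref{thm:sc}. The dimension is $t^{O(1)}e^t$.

\emph{Completeness.} Each set is a clique, so $m$ bins suffice.

\emph{Soundness.} Suppose that $tm$ bins suffice. By Lemma~\ref{lem:clique}, each bin is contained in a set or has at most $P^3$ elements. Then $tm$ sets cover all but $P^3tm$ elements, a contradiction.

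Since $\OPT\ge|V|/(kP)$ grows with the instance, every asymptotic ratio below $t$ is NP-hard. Given $d$, take the largest $t$ whose dimension is at most $d$ and pad with zero coordinates. Then $t\ge\ln d-O(\ln\ln d)$.

The second embedding has dimension $t^{O(1)}e^{2t}$ and $Q=2|V|+1=O_d(\OPT)$. It gives $t\ge\frac12\ln d-O(\ln\ln d)$.
\end{proof}

\section{Algorithms for Vector Bin Packing}\label{sec:alg}

\subsection{Rounding Fractional Covers}

We prove Theorem~\ref{thm:cover}. Let $x$ be the given fractional cover, and put
\[
\lambda=\lfloor(\ln\ln k)^{1/9}\rfloor,\quad h=\lambda^2,\quad N=\lambda^6,\quad W=(2h)^{4h},\quad r^*=\ln(k/\lambda).
\]
For large $k$ we have $\lambda\ge2$ and $W^N\le r^*$, since $N\ln W=O(\lambda^8\ln\lambda)$.

\smallskip\noindent\textbf{Algorithm.} Let time $r$ run from $0$ to $r^*$. Put $K=ke^{-r}$, and let $A$ be the set of elements not yet covered.
\begin{enumerate}
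\item Each set $S$ has an independent Poisson clock of rate $x_S$. Take $S$ when its clock rings.
\item While some set contains at least $K$ elements of $A$, take the first such set. We call this a \emph{greedy step}.
\item At time $r^*$, take one set for each element left in $A$.
\end{enumerate}
As $K$ decreases continuously from $k$, we always have
\[
M_S:=|S\cap A|/K\le1 .
\]
Greedy steps occur only when $K$ is an integer, and each covers exactly $K$ elements. Between $K=j$ and $K=j-1$, the set $S$ rings with probability $1-(1-1/j)^{x_S}$. The process can therefore be run in polynomial time, with negligible error from rounding these probabilities.

The \emph{drift} of a quantity is its expected rate of change due to the passage of time and to the clocks. Its expected total change is the integral of its expected drift, plus its expected change in greedy steps. Values at a given time are taken after the greedy steps at that time.

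Each element is hit by the clocks at rate $1$, so $|A|/K=\sum_Sx_SM_S$ has drift zero. This quantity starts at most $\tau$ and drops by $1$ in each greedy step. Hence there are at most $\tau$ greedy steps in expectation. The clocks take at most $r^*\tau$ sets in expectation. It remains to prove that
\begin{equation}\label{eq:goal}
\E|A(r^*)|\le12\tau .
\end{equation}

\noindent\textbf{Overview.} The trivial bound is $\lambda\tau$. To improve it, we find a time at which most pairs inside a set are hit almost independently. From then on we follow weights on $h$-tuples of such elements. Their total stays $O(\tau)$, and a typical uncovered element keeps weight about $1$ on its tuples. At the end, a tuple has at most $\lambda$ uncovered entries out of $h=\lambda^2$, so few elements can be uncovered.

\smallskip\noindent\textbf{Step 1. A time with few correlated pairs.} Let $c(u,v)=\sum_{S\ni u,v}x_S$, so that $c(v,v)=1$. Summing over ordered pairs, including $u=v$, define
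\[
P_\gamma=K^{-2}\sum_{u,v\in A:\ c(u,v)>\gamma}c(u,v),\qquad g=K^{-2}\sum_{u,v\in A}c(u,v)^2 .
\]

\begin{lemma}\label{lem:window}
There are deterministic $b\in[0,r^*]$ and $\gamma\in(0,1)$ with $\gamma(r^*-b)=1/(W-1)$ and $\E P_\gamma(b)\le6\tau/N$.
\end{lemma}

\begin{proof}
The factor $K^{-2}$ grows at rate $2$, and the pair $u,v$ is hit at rate $2-c(u,v)$. So $P_0$ has drift $g$, and $P_\gamma$ has drift at most $g$. We have $P_0=\sum_Sx_SM_S^2\le\tau$, and a greedy step lowers $P_0$ by at most $2$. Therefore $\E\int_0^{r^*}g\le3\tau$.

Among the $N$ intervals $[r^*-W^i,\,r^*-W^{i-1}]$, $i\in[N]$, choose one, say $[a,b]$, with $G:=\E\int_a^bg\le3\tau/N$. Put $\gamma=1/(b-a)$. Greedy steps only decrease $P_\gamma$, and $g\ge\gamma P_\gamma$. Thus for all $r\in[a,b]$,
\[
\E P_\gamma(b)\le\E P_\gamma(r)+G\le\E g(r)/\gamma+G .
\]
Averaging over $r$ gives $\E P_\gamma(b)\le2G$.
\end{proof}

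\noindent\textbf{Step 2. Weights on elements.} From now on $r\ge b$. Let $\xi_u=1/K$ while $u\in A$. If a greedy step after time $b$ covers $u$, \emph{freeze} $\xi_u$ at its current value for the rest of the process. In all other cases let $\xi_u=0$. Each $\xi_u$ is a martingale. Let $F_S$ be the sum of the frozen weights in $S$ at time $r^*$. Then $\sum_{u\in S}\xi_u\le1+F_S$ throughout. The next lemma is an instance of the classical energy inequality for increasing processes (see~\cite{Gar73}).

\begin{lemma}\label{lem:energy}
$\E F_S^j\le j!$ for all integers $j\ge1$.
\end{lemma}

\begin{proof}
We prove this for the weight $F$ frozen in $S$ from any reachable state onwards, including a state just before a greedy step. For $j=1$, the martingale property gives $\E F\le M_S\le1$. For $j>1$, let $a_i$ be the weight frozen in $S$ by the $i$th subsequent greedy step. Telescoping gives
\[
F^j\le j\sum_ia_i(a_i+a_{i+1}+\cdots)^{j-1}.
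\]
The state just before step $i$ determines $a_i$. Conditioning on that state and using induction, $\E F^j\le j\,(j-1)!\,\E\sum_ia_i\le j!$.
\end{proof}

Put $\Lambda_S=\lambda(1+F_S)$ and $Z=\sum_Sx_S\Lambda_S^{2h}$. The binomial theorem and Lemma~\ref{lem:energy} give
\begin{equation}\label{eq:Z}
\E Z\le3\lambda^{2h}(2h)!\,\tau .
\end{equation}

\noindent\textbf{Step 3. Weights on tuples.} Let $m_S=M_S(b)$. A \emph{tuple} $q$ consists of a set $S$ with $m_S\ge1/\lambda$ and a sequence $u_1,\dots,u_h\in S\cap A(b)$ with $c(u_i,u_j)\le\gamma$ for all $i\ne j$. Its entries are distinct because $\gamma<1$. Put $z_q=x_Sm_S^{1-h}$, and define
\[
Y=\sum_qz_q\prod_{i=1}^h\xi_{u_i},\qquad
X_v=\sum_{q:\,u_1=v}z_q\prod_{i=2}^h\xi_{u_i},\qquad
\Phi=\frac1K\sum_{v\in A}(1-X_v)^2 .
\]
Greedy steps do not change $Y$ or $X_v$, and they can only decrease $\Phi$.

\begin{lemma}\label{lem:Y}
$\E Y(r^*)\le2\tau$ and $\E\Phi(b)\le7\tau/\lambda$.
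\end{lemma}

\begin{proof}
At time $b$, a set $S$ has $Km_S$ uncovered elements, each of weight $1/K$. So $S$ contributes at most $x_S$ to each $X_v$ and at most $x_Sm_S$ to $Y$. In particular $X_v(b)\le1$ and $Y(b)\le\tau$.

A nonzero term of $Y$ with $j$ entries in $A$ grows at rate $j$. By inclusion--exclusion it is killed at rate at least $j-\binom j2\gamma$. So $Y$ has drift at most $h^2\gamma Y$, and $\E Y(r^*)\le e^{h^2/(W-1)}\tau\le2\tau$.

Since $0\le X_v(b)\le1$, at time $b$ we have
\[
\Phi\le\frac1K\sum_{v\in A}(1-X_v)=\sum_Sx_Sm_S-Y .
\]
The sets with $m_S<1/\lambda$ contribute at most $\tau/\lambda$ to this difference. For any other set, let $n_S$ count the ordered pairs in $S\cap A$ with $c(u,v)>\gamma$. A random sequence from $S\cap A$ fails to form a tuple with probability at most $h^2n_S/(Km_S)^2$. So $S$ contributes at most $\lambda h^2x_Sn_S/K^2$. These terms sum to at most $\lambda h^2P_\gamma(b)$, whose expectation is at most $6\tau/\lambda$ by Lemma~\ref{lem:window}.
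\end{proof}

\begin{lemma}\label{lem:drift}
The drift of $\Phi$ is at most $2h^2\gamma Z$.
\end{lemma}

\begin{proof}
Fix $v\in A$. The growth of $1/K$ cancels the rate at which $v$ itself is hit. For a set $T\not\ni v$, let $D_{T,v}$ be the decrease in $X_v$ if $T$ rings. Let $\beta_v$ be the growth rate of $X_v$ between rings, minus $\sum_{T\not\ni v}x_TD_{T,v}$. Expanding the square shows that the drift of $\Phi$ is
\begin{equation}\label{eq:drift}
\frac1K\sum_{v\in A}\Bigl(2(X_v-1)\beta_v+\sum_{T\not\ni v}x_TD_{T,v}^2\Bigr).
\end{equation}

Consider a nonzero term of $X_v$ with $j$ of $u_2,\dots,u_h$ in $A$. It grows at rate $j$. Sets avoiding $v$ kill it at a rate between $j-\binom{j+1}2\gamma$ and $j$. Hence $0\le\beta_v\le h^2\gamma X_v/2$. Also $X_v\le\sum_{S\ni v}x_S\Lambda_S^h$, so $X_v^2\le\sum_{S\ni v}x_S\Lambda_S^{2h}$ by Cauchy--Schwarz. As $|S\cap A|\le K$, the first part of~\eqref{eq:drift} is at most
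\[
\frac{h^2\gamma}K\sum_{v\in A}X_v^2\le h^2\gamma Z .
\]

For $u\in A$, let $y(u,v)$ be the part of $X_v$ coming from tuples with $u$ among $u_2,\dots,u_h$. It vanishes unless $c(u,v)\le\gamma$, and it is at most $(h/K)\sum_{S\ni u,v}x_S\Lambda_S^h$. By Cauchy--Schwarz,
\[
y(u,v)^2\le\frac{h^2\gamma}{K^2}\sum_{S\ni u,v}x_S\Lambda_S^{2h},
\qquad\text{so}\qquad\sum_{u,v\in A}y(u,v)^2\le h^2\gamma Z .
\]
Finally, $D_{T,v}\le\sum_{u\in T\cap A}y(u,v)$, so $D_{T,v}^2\le K\sum_{u\in T\cap A}y(u,v)^2$. Since $\sum_{T\ni u}x_T=1$, the second part of~\eqref{eq:drift} is at most $\sum_{u,v\in A}y(u,v)^2\le h^2\gamma Z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
By~\eqref{eq:Z} and Lemmas~\ref{lem:window}, \ref{lem:Y} and~\ref{lem:drift},
\[
\E\Phi(r^*)\le\frac{7\tau}\lambda+\frac{6h^2\lambda^{2h}(2h)!}{W-1}\,\tau\le\frac{8\tau}\lambda .
\]
At time $r^*$ we have $K=\lambda$, so each tuple has at most $\lambda$ entries in $A$. Permuting the entries of a tuple does not change its term in $Y$. Therefore
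\[
\sum_{v\in A}X_v=\lambda\sum_{q:\,u_1\in A}z_q\prod_{i=1}^h\xi_{u_i}\le\lambda\cdot\frac\lambda h\,Y=Y .
\]
Using $1\le2X_v+(1-X_v)^2$, we get $|A|\le2Y+\lambda\Phi$, which proves~\eqref{eq:goal}. The cover has expected size at most $(r^*+13)\tau$.
\end{proof}

\subsection{From Covers to Packings}

Let $x$ solve the configuration LP within a factor $1+1/d$, and let $\tau$ be its value. As in Round \& Approx~\cite{BCS09}, we first sample configurations: run their clocks for time $r$, and open a bin for each one that rings. An item \emph{survives} if no configuration containing it rings.

\begin{lemma}\label{lem:var}
Give the items weights $a_v\ge0$ so that every configuration weighs at most $\kappa$. The total weight $L$ of the survivors satisfies $\E\max(L-2\E L,0)\le\kappa/4$.
\end{lemma}

\begin{proof}
The survival indicators of $u$ and $v$ have covariance $e^{-2r}(e^{rc(u,v)}-1)$, which is at most $e^{-r}c(u,v)$ by convexity. Thus
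\[
\mathrm{Var}\,L\le e^{-r}\sum_Sx_S\Bigl(\sum_{v\in S}a_v\Bigr)^2\le\kappa\,\E L .
\]
The claim is trivial if $\E L=0$. Otherwise apply $\max(y-\mu,0)\le y^2/(4\mu)$ with $y=L-\E L$ and $\mu=\E L$.
\end{proof}

Call an item \emph{small} if all its entries are at most $1/5$, and \emph{large} otherwise. A configuration holds at most $4d$ large items.

\begin{lemma}\label{lem:small}
If $r\ge\frac12\ln d$, the small survivors can be packed in polynomial time into at most $12\tau+O_d(1)$ bins in expectation.
\end{lemma}

\begin{proof}
Let $\ell$ be the largest coordinate of their sum. Applying Lemma~\ref{lem:var} to each coordinate gives $\E\ell\le2\tau/\sqrt d+d/4$.

Place these items independently and uniformly into $\lfloor4\sqrt d\,\ell\rfloor+1$ bins. Reject an item if the other items in its bin have load above $4/5$ in some coordinate. The remaining items fit. In a given coordinate, this load is a sum of independent variables in $[0,1/5]$ with mean at most $\nu=1/(4\sqrt d)$. By the Chernoff bound it exceeds $4/5$ with probability at most $(5e\nu/4)^4\le d^{-2}$. So each item is rejected with probability at most $1/d$.

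The $\ell_\infty$ norms of all these items sum to at most $d\ell$, so those of the rejected items sum to at most $\ell$ in expectation. Next Fit, with the norms as sizes, packs the rejected items into at most $2\ell+1$ bins in expectation. The total is at most $6\sqrt d\,\ell+2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
Restrict the configurations to the large items, and run the algorithm of Theorem~\ref{thm:cover} with $k=4d$. When a clock rings, put the whole configuration in a bin, including its small items. This packs all large items in at most $(r^*+13)\tau$ bins in expectation. Since $r^*\ge\frac12\ln d$, Lemma~\ref{lem:small} handles the rest. Both claims follow, because $\tau$ is within a factor $1+1/d$ of the LP value.
\end{proof}

\subsection{Inputs of Bounded Precision}

We round the items to few types and use the fact that sampling thins every type evenly, as Bansal and Khan~\cite{BK14} did for geometric packing.

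Round an entry $a\in(0,\frac12]$ up to a power of $2$. For $a\in(\frac12,1)$, round $1-a$ down to a power of $2$. Leave $0$ and $1$ unchanged. The rounded entry $\bar a$ satisfies
\[
a\le\bar a\le2a\qquad\text{and}\qquad1-\bar a\ge(1-a)/2 .
\]
There are $J=O_d(\log^dQ)$ possible rounded vectors, which we call \emph{types}.

\begin{lemma}\label{lem:split}
Every configuration can be split into $O(\sqrt d)$ parts that fit after rounding.
\end{lemma}

\begin{proof}
Fix a coordinate, with entries $a_v$. A part fits in this coordinate after rounding if its load is at most $1/2$. It also fits if it contains an item $v$ whose companions have load at most $(1-a_v)/4$.

Split the configuration at random into $p=\lceil\sqrt d\rceil$ parts. At most three items have $a_v>1/4$. By Markov's inequality, each of them violates the second condition with probability at most $4/p$. A part with no such item and with load above $1/2$ has $\sum_{u\ne v}a_ua_v>1/8$. The total of this sum over all parts has expectation at most $1/p$. So the coordinate fails with probability at most $20/p$, and some split has at most $20d/p$ failing coordinates.

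Repair these coordinates one at a time. Isolate the items with $a_v>1/4$. At most one other part has load above $1/2$; cut it greedily into at most four parts of load at most $1/2$. This adds at most six parts, and refinement never spoils another coordinate. We end with at most $p+120d/p$ parts.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:prec}(b)]
Sample for time $r=\frac12\ln d$, and pack the small survivors by Lemma~\ref{lem:small}. Suppose that type $\theta$ has $n_\theta$ large items, of which $n'_\theta$ survive. Consider the LP with one variable for each multiset of large types that fits, and with the constraint that each type $\theta$ be covered $n'_\theta$ times. It has polynomial size for fixed $d$.

By Lemma~\ref{lem:split}, the demands $n_\theta$ can be met with $O(\sqrt d)\OPT$ bins. Scale this solution by $2/\sqrt d$. It then has value $O(\OPT)$ and meets the demands $2\E n'_\theta$. Cover the excess by singletons. By Lemma~\ref{lem:var} with $\kappa=4d$, this costs at most $dJ$ in expectation. So the LP has expected value $O(\OPT)+dJ$. Rounding up an optimal basic solution adds at most $J$ bins.
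\end{proof}

\section{Vector Scheduling}\label{sec:vs}

We use all $6^\ell$ labelings of Theorem~\ref{thm:lc} at once, one for each machine. The idea of tiling all the labels by satisfying labelings is due to Feige and Kilian~\cite{FK98}, and was used for the domatic number in~\cite{FHKS02}.

\begin{proof}[Proof of Theorem~\ref{thm:vs}]
Let $B=\lceil\log_2n\rceil$, and take the least $\ell$ with $2^{-c_0\ell}<B^{-2}$. There are $6^\ell$ machines, and there is a job for each $(v,a)\in L\times\Sigma_L$. Each coordinate is the indicator of a set of jobs. We use the following sets:
\begin{enumerate}
\item $\{v\}\times\Sigma_L$, for each $v\in L$;
\item for each $u\in R$, every set of $B$ jobs $(v_i,a_i)$ such that each $v_i$ is adjacent to $u$ and the labels $\pi_{v_iu}(a_i)$ are distinct.
\end{enumerate}
Then $d\le|L|+|R|\,30^{\ell B}=2^{O(B\log B)}$. So the reduction takes time $n^{O(\log\log n)}$, and $B=\Omega(\log d/\log\log d)$.

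\emph{Completeness.} Give machine $i$ the jobs $(v,\sigma_i(v))$, where $\sigma_i$ is the $i$th labeling. Every job is assigned exactly once. A machine has one job for each $v$, and all its jobs adjacent to $u$ project to $\sigma_i(u)$. So the makespan is $1$.

\emph{Soundness.} Suppose the makespan is below $B$. Some machine has at least $|L|$ jobs. By the first kind of coordinate, they involve at least $|L|/B$ left vertices. Label each of these vertices by one of its jobs on this machine. By the second kind of coordinate, the labeled neighbors of each $u\in R$ project to fewer than $B$ labels. Give $u$ the most frequent one. This satisfies at least a $B^{-2}$ fraction of the edges, a contradiction.
\end{proof}

\section{Conclusion}\label{sec:conc}

Three questions remain open.
\begin{enumerate}
\item The saving over $\ln d$ for Vector Bin Packing lies between $\Omega(\ln\ln\ln d)$ and $O(\ln\ln d)$. We have not determined its order. The same gap now stands for unweighted set cover with sets of size at most $d$.
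\item The additive term in Theorem~\ref{thm:prec}(b) is negligible when $\log Q=\OPT^{o(1)}$. How does the threshold move from $\frac12\ln d$ to $\ln d$ as the number of bits grows?
\item Does Theorem~\ref{thm:vs} hold assuming only $\mathsf P\ne\mathsf{NP}$?
\end{enumerate}

\appendix
\section{Hardness of Set Cover with Small Intersections}\label{app}

We prove Theorem~\ref{thm:sc}. Apply Theorem~\ref{thm:lc} with the least $\ell$ for which $\epsilon:=2^{-c_0\ell}\le(t+3)^{-5}$. Put
\[
P=30^\ell,\qquad M=\lceil2P^6e^{t+3}\rceil,\qquad N=M^4,\qquad k=PM .
\]
Then $t+3\le P=t^{O(1)}$, and all these parameters are constants.

The sets will be indexed by \emph{triples} $(v,a,j)\in L\times\Sigma_L\times[N]$. For $u\in R$ with neighborhood $\Gamma(u)$, a \emph{point at $u$} is a pair of maps
\[
\phi:\Sigma_R\to\Gamma(u),\qquad\psi:\Gamma(u)\times\Sigma_L\to[N].
\]
The triple $(v,a,j)$ \emph{covers} this point if $v\in\Gamma(u)$, $\phi(\pi_{vu}(a))=v$ and $\psi(v,a)=j$. The domain of $\psi$ has size $P$. So at most $P$ triples cover a given point, and only $PN$ triples are relevant at $u$. For a collection $\cC$ of triples, let $\beta_u(\cC)$ be the probability that $\cC$ does not cover a uniformly random point at $u$.

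\begin{lemma}\label{lem:gadget}
For each $u$ there is a list $V_u$ of $MN$ points at $u$ such that:
\begin{enumerate}
\item[(i)] each triple covers at most $2M$ of them;
\item[(ii)] two distinct triples cover at most two of them in common;
\item[(iii)] every $\cC$ with $\beta_u(\cC)\ge8P/M$ leaves at least $\beta_u(\cC)MN/2$ of them uncovered.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose the points independently and uniformly. By the Chernoff bound, (i) fails with probability at most $PNe^{-M/3}$. Distinct triples with the same $(v,a)$ cover no common point. So if (ii) fails, then three of the maps $\psi$ agree in two positions. This has probability at most $P^2(MN)^3/N^4=P^2/M$. For a fixed $\cC$, the Chernoff bound shows that (iii) fails with probability at most $\exp(-\beta_u(\cC)MN/8)\le e^{-PN}$. There are $2^{PN}$ relevant collections. The total failure probability is less than $1$ for large $t$.
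\end{proof}

\noindent\textbf{Reduction.} Find each $V_u$ by exhaustive search, in constant time. Let $V$ be their disjoint union, and let each triple define the set of elements that it covers. Since the left degree is $2^\ell$, the sets have size at most $2^{\ell+1}M\le k$, and two sets share at most $2^{\ell+1}\le P$ elements. Put $m=N|L|$.

\smallskip\noindent\textbf{Completeness.} Given a satisfying labeling $\sigma$, take all triples $(v,\sigma(v),j)$. A point $(\phi,\psi)$ at $u$ is covered by the one with $v=\phi(\sigma(u))$ and $j=\psi(v,\sigma(v))$.

\smallskip\noindent\textbf{Soundness.} Let $|\cC|\le tm$. Let $x_{v,a}$ be the fraction of $j\in[N]$ with $(v,a,j)\in\cC$, and let $w_v=\sum_ax_{v,a}$. Then $\E_vw_v\le t$. For an edge $vu$ and $b\in\Sigma_R$, put
\[
y_{vu,b}=1-\prod_{a:\,\pi_{vu}(a)=b}(1-x_{v,a}),\qquad p_{u,b}=\E_{v\in\Gamma(u)}\,y_{vu,b}.
\]
Different labels $b$ involve disjoint coordinates of $(\phi,\psi)$, so
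\[
\beta_u(\cC)=\prod_b(1-p_{u,b}).
\]
Let $s_u=\sum_bp_{u,b}$ and $p_u=\max_bp_{u,b}$. We have $y_{vu,b}\le\sum_{a:\,\pi_{vu}(a)=b}x_{v,a}$, so biregularity gives $\E_us_u\le t$.

Label each $u$ by a label $b_u$ attaining $p_u$. Label each $v$ with $w_v>0$ by $a$ with probability $x_{v,a}/w_v$, and label the other left vertices arbitrarily. Write $y_{vu}=y_{vu,b_u}\in[0,1]$. The edge $vu$ is satisfied with probability at least $y_{vu}/w_v$, where $0/0=0$. By Cauchy--Schwarz and the soundness of Label Cover,
\[
(\E_up_u)^2=(\E_{vu}y_{vu})^2\le\E_{vu}\bigl[y_{vu}^2/w_v\bigr]\,\E_vw_v\le\epsilon t\le(t+3)^{-4}.
\]
Hence $\E_u[s_u+(t+2)(t+3)p_u]\le t+1$. By Markov's inequality, at least a $1/(t+2)$ fraction of the vertices $u$ have both $s_u\le t+2$ and $p_u\le1/(t+3)$. For each such $u$, the inequality $1-p\ge e^{-p/(1-p)}$ gives
\[
\beta_u(\cC)\ge\exp\Bigl(-\frac{s_u}{1-p_u}\Bigr)\ge e^{-(t+3)}\ge\frac{2P^6}M .
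\]
By Lemma~\ref{lem:gadget}(iii), at least $P^6N$ elements of $V_u$ are uncovered. Since $|R|\ge|L|/P$, the total number of uncovered elements is at least
\[
\frac{|R|}{t+2}\,P^6N\ge P^4m>P^3tm .
\]
This proves Theorem~\ref{thm:sc}.\qed

\end{document}
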